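\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\bk{\Bbbk}
\newcommand\Zb{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\CC{\mathcal{C}}
\newcommand\CD{\mathcal{D}}
\newcommand\CE{\mathcal{E}}
\newcommand\CG{\mathcal{G}}
\newcommand\CH{\mathcal{H}}
\newcommand\CL{\mathcal{L}}
\newcommand\CM{\mathcal{M}}
\newcommand\CR{\mathcal{R}}
\newcommand\CO{\mathcal{O}}
\newcommand\CS{\mathcal{S}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
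\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Reconstruction of non-semisimple ribbon categories\\ from mapping class group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\CC$ be a finite ribbon category over an algebraically closed field of characteristic zero, not necessarily semisimple or non-degenerate. We prove that the handlebody group representations of $\CC$ determine it up to twisting the braiding by the Koszul sign of a $\Zb_2$-grading. It is enough to know these representations projectively and in infinitely many genera, with no compatibility between different genera. In particular, Lyubashenko's representations of the mapping class groups of closed surfaces determine a non-semisimple modular category up to the same ambiguity, which cannot be removed.
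\end{abstract}

\tableofcontents

\section{Introduction}

A modular fusion category gives a projective representation of the mapping class group of every closed surface \cite{Tur94}. Wen \cite{Wen90} proposed that these representations characterize a topological order, that is, the underlying unitary modular category. Genus one is not enough: Mignard and Schauenburg \cite{MS17} found inequivalent modular categories with the same modular data. Their smallest examples were later separated by link invariants \cite{BDGRTW19} and by the representations in genus two \cite{WW19}.

The representations exist in much greater generality. Every finite ribbon category $\CC$ contains a canonical Hopf algebra, the coend $L=\int^X X^*\otimes X$, and the handlebody group of genus $n$ acts on
\[
V_n=\Hom_\CC(\one,L^{\otimes n}) .
\]
When the braiding is non-degenerate, this action extends to Lyubashenko's projective representation of the mapping class group of the closed surface \cite{Lyu95,KL01,DGGPR20}. Small quantum groups and logarithmic conformal field theories supply examples that are not semisimple. In this paper we solve the reconstruction problem in this generality.

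One ambiguity is visible at once. If $\CC$ is $\Zb_2$-graded, we may multiply the braiding of two odd objects by $-1$ and keep the twist. We call the result a \emph{sign twist} of $\CC$; it has the same representations as $\CC$. Our main result, Theorem \ref{thm:main}, says that in characteristic zero there is no other ambiguity:
\begin{itemize}
\item Two finite ribbon categories have projectively equivalent handlebody group representations in infinitely many genera if and only if one is equivalent to a sign twist of the other.
\item The same holds for modular categories, semisimple or not, and the representations of the mapping class groups of closed surfaces.
\end{itemize}
For semisimple categories both statements hold in every characteristic.

The closest earlier results start from more data. Once-extended three-dimensional field theories are classified in terms of modular fusion categories \cite{BDSV15,Lim26}. Without semisimplicity, M\"uller and Woike \cite{MW20,MW22} classified consistent systems of handlebody group representations, and Brochier and Woike \cite{BW22} classified modular functors. In these theorems the category of boundary labels and the gluing maps are part of the input. Here the input is a sequence of unrelated representations, with no labels and no preferred bases. Individual features of $\CC$, such as the order of its twist, were known to be reflected in such representations \cite{MW23}.

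Two features of the semisimple theory are missing in our setting. The representations are not determined by their characters, and the characters do not determine the category up to sign twist (Example \ref{expl:characters}). Also, the functor $\Hom(\one,-)$ is not exact. We therefore work with ranks of operators, up to errors that are negligible in large genus. A handle slide acts by the operator $W=(1\otimes\mu)(\Delta\otimes1)$, the braided analogue of the multiplicative unitary of Baaj and Skandalis \cite{BS93}. The main observation is that sliding one handle over many others recovers the unit, the counit and the integrals of $L$, up to operators of negligible rank. Hence an arbitrary intertwiner almost preserves all Hopf algebra operations. A theorem of Auslander and a Tannakian argument turn this approximate statement into an exact one, which identifies the tensor subcategories generated by the two coends. The rest of the category is recovered from the comodules over $L$.

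The paper is organized as follows. Section \ref{sec:prelim} collects facts about gradings and the coend, and two results of linear algebra. Section \ref{sec:reps} recalls the representations and then studies the subcategory generated by $L$ and the handle slide. The reconstruction theorem is proved in Section \ref{sec:main}.

\medskip
\noindent\textbf{Notations and Conventions.} The field $\bk$ is algebraically closed, of arbitrary characteristic unless stated otherwise. Finite tensor categories are as in \cite{EGNO15}; in particular the unit $\one$ is simple. We suppress associators. A \emph{finite ribbon category} is a finite tensor category with a braiding $c$ and a ribbon twist $\theta$. We write $m_{X,Y}=c_{Y,X}c_{X,Y}$, so that $\theta_{X\otimes Y}=m_{X,Y}(\theta_X\otimes\theta_Y)$. The same category with the inverse braiding is $\overline\CC$. An object is \emph{trivial} if it is a direct sum of copies of $\one$, and $\CC$ is \emph{modular} if every $X$ with $m_{X,-}=1$ is trivial. Tensor subcategories are full and closed under subquotients. We put $V(X)=\Hom(\one,X)$ and $f_*=V(f)$. The Frobenius--Perron dimension of $X$ is denoted by $|X|$. It is additive, multiplicative and invariant under duals, and $\dim V(X)\le|X|$.

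\section{Preliminaries}\label{sec:prelim}

\subsection{Finite tensor categories and gradings}\label{sec:gradings}

In a finite tensor category, projective objects are injective, and they are preserved by duals and by tensoring with any object \cite[Sections 4.2 and 6.1]{EGNO15}. Hence a projective subquotient of an object is a direct summand, and tensoring with a projective object splits every epimorphism.

Let $\CC=\bigoplus_{u\in U}\CC_u$ be faithfully graded by a finite abelian group. We use two facts.
\begin{enumerate}[(G1)]
\item Let $X\in\CC_u$ be simple. Every $Y\in\CC_u$ is a quotient of $(Y\otimes X^*)\otimes X$. The functor $Y\mapsto Y\otimes X^*$ identifies the left $\CC_0$-module category $\CC_u$ with the category of right modules over the algebra $X\otimes X^*$ in $\CC_0$ \cite[Section 7.10]{EGNO15}.
\item The tensor product induces bimodule equivalences $\CC_u\boxtimes_{\CC_0}\CC_v\simeq\CC_{u+v}$. This is \cite[Theorem 6.1]{ENO10}; see \cite{MM17,DN20} for the non-semisimple case.
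\end{enumerate}

The \emph{centralizer} of a tensor subcategory $\CD$ of a braided category consists of the objects $X$ with $m_{X,Y}=1$ for all $Y\in\CD$.

\begin{thm}[{\cite[Section 4]{Shi19}}]\label{thm:centralizer}
Every tensor subcategory of the Drinfeld center $Z(\CC)$ of a finite tensor category is equal to its double centralizer.
\end{thm}

\subsection{The coend}

Let $\CC$ be a finite ribbon category. Its coend $L$ carries a natural transformation $\delta_X\colon X\to X\otimes L$ which is universal: every natural transformation $X\to X\otimes Y$ equals $(1\otimes f)\delta_X$ for a unique $f\colon L\to Y$. It is a Hopf algebra $(L,\mu,\eta,\Delta,\eps,S)$ in $\CC$ \cite{Maj93,Lyu95}, with two further morphisms $\vartheta^\pm\colon L\to\one$. These are determined by
\begin{equation}\label{eq:coend}
\begin{gathered}
(\delta_X\otimes1)\delta_X=(1\otimes\Delta)\delta_X,\qquad (1\otimes\eps)\delta_X=1,\qquad (1\otimes\vartheta^\pm)\delta_X=\theta_X^{\pm1},\\
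\delta_{X\otimes Y}=(1\otimes1\otimes\mu)(1\otimes c_{L,Y}\otimes1)(\delta_X\otimes\delta_Y),\qquad \delta_\one=\eta .
\end{gathered}
\end{equation}
We write $L^n=L^{\otimes n}$, $1_n=1_{L^n}$, $V_n=V(L^n)$ and $d=|L|$. Without subscripts, $c$ means $c_{L,L}$. Put
\[
T^{\pm1}=(1\otimes\vartheta^\pm)\Delta,\qquad
\omega=\vartheta^+\mu(T^{-1}\otimes T^{-1}),\qquad
a_Y=(1\otimes\omega)(c_{L,Y}\otimes1)(1\otimes\delta_Y).
\]
Then $\delta_X\theta_X^{\pm1}=(1\otimes T^{\pm1})\delta_X$, and therefore
\begin{equation}\label{eq:monodromy}
m_{X,Y}=\theta_{X\otimes Y}(\theta_X^{-1}\otimes\theta_Y^{-1})=(1\otimes a_Y)(\delta_X\otimes1).
\end{equation}

The morphism $\ell=(1\otimes\mu)(c\otimes1)$ is a left action of $L$ on $L^2$. Naturality of $\delta$ with respect to the morphism $\delta_X$ gives $\ell(1\otimes\delta_L)\Delta=\Delta$. Convolving with the antipode, we get
\begin{equation}\label{eq:adjoint}
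\delta_L=(1\otimes\mu)(c\otimes1)(S\otimes\Delta)\Delta .
\end{equation}

Let $\CC^L$ be the tensor category of right $L$-comodules $(M,\rho_M)$ in $\CC$. The following theorem is due to Lyubashenko; see \cite[Section 3.4]{Shi19}.

\begin{thm}\label{thm:comodules}
The functor $\Xi\colon\overline\CC\boxtimes\CC\to\CC^L$, $X\boxtimes Y\mapsto(X\otimes Y,1\otimes\delta_Y)$, is an equivalence.
\end{thm}

The isomorphisms $1\otimes c_{Y_1,X_2}\otimes1$ make $\Xi$ a tensor functor. Under $\Xi$, the braiding and the natural automorphism $1\boxtimes\theta$ become
\begin{equation}\label{eq:comodule_braiding}
c_{N,M}^{-1}(1\otimes a_N)(\rho_M\otimes1)\colon M\otimes N\to N\otimes M
\qquad\text{and}\qquad (1\otimes\vartheta^+)\rho_M .
\end{equation}
Indeed, for $M=\Xi(X\boxtimes Y)$ the first morphism equals $(c_{N,X}^{-1}\otimes1)(1\otimes c_{Y,N})$ by \eqref{eq:monodromy}. This is the half-braiding given by the canonical braided functor $\overline\CC\boxtimes\CC\to Z(\CC)$. The general case follows by naturality.

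\begin{cor}\label{cor:trivial}
The kernel of $\delta_X-1\otimes\eta$ is the largest trivial subobject $V(X)\otimes\one$ of $X$.
\end{cor}

\begin{proof}
The kernel $K$ contains every trivial subobject. Theorem \ref{thm:comodules} gives $\one\boxtimes K\simeq K\boxtimes\one$, so $K$ is trivial.
\end{proof}

\subsection{Integrals}

\begin{thm}[{\cite{BKLT00}, \cite[Section 4.2]{KL01}}]\label{thm:integrals}
There are an invertible object $\alpha$ and morphisms $\Lambda\colon\alpha\to L$ and $\lambda\colon L\to\alpha$ with $\lambda\Lambda=1$ and the following properties.
\begin{enumerate}[(1)]
\item A morphism $f\colon X\to L$ satisfies $\mu(1\otimes f)=\eps\otimes f$ if and only if it factors through $\Lambda$.
\item A morphism $q\colon L\to X$ satisfies $(q\otimes1)\Delta=q\otimes\eta$ if and only if it factors through $\lambda$.
\item The pairing $\lambda\mu\colon L\otimes L\to\alpha$ is non-degenerate.
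\end{enumerate}
\end{thm}

Thus $\pi=\eta\eps$ and $\varpi=\Lambda\lambda$ are idempotent endomorphisms of $L$, with images $\one$ and $\alpha$. The object $\alpha$ has finite order, since $\CC$ has finitely many simple objects.

\begin{defn}
The \emph{generators} are $\mu,\eta,\Delta,\eps,S,c^{\pm1},\vartheta^\pm$ and $\varpi$. A \emph{structure morphism} $L^i\to L^j$ is a morphism given by an expression in the generators and identities, using compositions, tensor products and linear combinations.
\end{defn}

By \eqref{eq:coend} and \eqref{eq:adjoint}, each $\delta_{L^n}$ is a structure morphism, given by an expression that does not depend on $\CC$.

\subsection{Two results of linear algebra}

\begin{thm}[\cite{Aus82,Bon89}]\label{thm:Auslander}
Let $M,M'$ be finite-dimensional representations of a finite quiver. If $\dim\Hom(R,M)=\dim\Hom(R,M')$ for every finite-dimensional representation $R$, then $M\simeq M'$.
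\end{thm}

Oriented cycles cause no difficulty, since $M$ and $M'$ are modules over a common finite-dimensional quotient of the path algebra. The next lemma is an elementary relative of the uniqueness of fiber functors \cite{Del90}, for tensor powers without duals.

\begin{lem}\label{lem:Tannaka}
Let $E,E'$ be finite-dimensional vector spaces with linear maps $t_i\colon E^{\otimes a_i}\to E^{\otimes b_i}$ and $t'_i\colon E'^{\otimes a_i}\to E'^{\otimes b_i}$. Suppose that for every $r$ there are isomorphisms $\psi_s\colon E^{\otimes s}\to E'^{\otimes s}$, $0\le s\le r$, which commute with permutations of the factors and satisfy
\[
\psi_{b_i+s}(t_i\otimes1)=(t'_i\otimes1)\psi_{a_i+s}\qquad\text{whenever } a_i+s\le r\text{ and }b_i+s\le r .
\]
Then there is an isomorphism $\phi\colon E\to E'$ with $\phi^{\otimes b_i}t_i=t_i'\phi^{\otimes a_i}$ for all $i$.
\end{lem}

\begin{proof}
Identify $E$ and $E'$ with the same coordinate space, and suppose that there is no such $\phi$. By the Nullstellensatz, some power $\det(\phi)^k$ is a linear combination of entries of the matrices
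\begin{equation}\label{eq:ideal}
\phi^{\otimes(b_i+s)}(t_i\otimes1)-(t_i'\otimes1)\phi^{\otimes(a_i+s)} .
\end{equation}
Take $r$ larger than all the degrees that occur. A polynomial of degree at most $r$ can be written as $\sum_s\ell_s(\phi^{\otimes s})$ with linear forms $\ell_s$. The number $\sum_s\ell_s(\psi_s)$ depends only on the polynomial, because $\psi_s$ is a symmetric tensor in $\Hom(E,E')^{\otimes s}$. This substitution kills the entries of \eqref{eq:ideal}. Writing $\det(\phi)^k=\ell(\phi^{\otimes s})$ with $s=k\dim E$, we get $\ell(\psi_s)=0$.

On the other hand, $\ell(\phi_1^{\otimes s}\phi_2^{\otimes s})=\ell(\phi_1^{\otimes s})\ell(\phi_2^{\otimes s})$ is an identity of polynomials in $\phi_1$ and $\phi_2$. Substituting the symmetric tensors $\psi_s^{-1}$ and $\psi_s$ gives $1=\ell(\psi_s^{-1})\ell(\psi_s)=0$, a contradiction.
\end{proof}

\section{Ribbon categories and handlebody groups}\label{sec:reps}

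\subsection{The representations and sign twists}\label{sec:definition}

Let $\CH_n$ be the mapping class group of the handlebody of genus $n$, relative to a disk in its boundary. We recall its action on $V_n$.

Handlebodies with a disk, and isotopy classes of embeddings relative to the disk, form a braided monoidal category whose automorphism groups are the $\CH_n$. It is opposite to Habiro's category of bottom tangles in handlebodies. As a braided monoidal category it is generated by a Hopf algebra structure on the solid torus and two twist forms \cite[Section 14.4]{Hab06}, \cite{HM21}. Evaluating the images of the cores of the handles as ribbon tangles defines a braided functor to $\CC$. This functor sends the solid torus, its Hopf algebra structure and its twist forms to those of $L$. In particular $\CH_n$ acts on $L^n$ and on $V_n$.

If $\CC$ is modular, the functor extends, projectively and with the help of the integral, to cobordisms between connected surfaces with one boundary circle \cite{KL01}. This gives Lyubashenko's projective representation of the mapping class group of the closed surface $\Sigma_n$ on $V_n$. Its pullback to $\CH_n$ is the projectivization of the representation above. See also \cite{DGGPR20,MW20}.

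For the reconstruction we use only three kinds of elements of $\CH_n$: sliding a handle over its neighbor, exchanging two adjacent handles, and twisting along a meridian. They act on adjacent factors of $L^n$ by
\[
W=(1\otimes\mu)(\Delta\otimes1),\qquad c,\qquad T .
\]
The inverse of $W$ is $(1\otimes\mu)(1\otimes S\otimes1)(\Delta\otimes1)$. Two representations are \emph{projectively equivalent} if some linear isomorphism intertwines the action of each group element up to a scalar.

\begin{defn}
Let $\CC=\CC_{\bar0}\oplus\CC_{\bar1}$ be a $\Zb_2$-grading, possibly with $\CC_{\bar1}=0$. The associated \emph{sign twist} of $\CC$ is the same tensor category, with the same twist and with the braiding $(-1)^{ij}c_{X,Y}$ for $X\in\CC_i$ and $Y\in\CC_j$.
\end{defn}

A sign twist has the same $m_{X,Y}$ as $\CC$. So it is a finite ribbon category, and it is modular if $\CC$ is.

\begin{prop}\label{prop:easy}
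A sign twist of $\CC$ has the same representations of $\CH_n$ as $\CC$. In the modular case it has the same projective representations of the mapping class groups of closed surfaces.
\end{prop}

\begin{proof}
The object $L$ is a quotient of a sum of objects $X^*\otimes X$ with $X$ homogeneous, so it is even. Hence $c_{L,Y}$ is unchanged for every $Y$. By \eqref{eq:coend}, so are the Hopf algebra structure and $\vartheta^\pm$, and therefore also the integral.
\end{proof}

\begin{expl}\label{expl:characters}
Let $\bk$ have characteristic zero. Consider the finite-dimensional supermodules over the exterior algebra on two odd primitive elements $x,y$. For $t\in\bk$, compose the usual symmetry with $\exp\bigl(t(x\otimes y-y\otimes x)\bigr)$, and take $\exp(2txy)$ as the twist. This defines a finite ribbon category $\CS_t$. Rescaling $x$ shows that $\CS_t\simeq\CS_1$ for $t\ne0$.

The spaces $V_n$ do not depend on $t$, and $\CH_n$ acts by matrices that are polynomial in $t$. Hence $\CS_0$ and $\CS_1$ have the same characters in every genus. They are not sign twists of each other, because only $\CS_0$ is symmetric.
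\end{expl}

\subsection{The subcategory generated by the coend}

Let $\CC_L\subseteq\CC$ consist of the subquotients of finite direct sums of powers of $L$. By Theorem \ref{thm:integrals} we have $L^*\simeq\alpha^{-1}\otimes L\in\CC_L$, so $\CC_L$ is a finite tensor category. In the next lemma, projectivity refers to $\CC_L$.

\begin{lem}\label{lem:growth}
\begin{enumerate}[(1)]
\item There is $a\ge1$ such that every indecomposable projective object is a direct summand of $L^a$.
\item There are decompositions $L^n=P_n\oplus R_n$ with $P_n$ projective and $|R_n|=o(d^n)$.
\item There is $\gamma>0$ such that $\gamma d^n\le\dim V_n\le d^n$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because projective subquotients are summands and $\one$ is a summand of $L$. Write $L^a=P\oplus R$, where $P$ is the sum of the indecomposable projectives. For $n=ka+j$ with $0\le j<a$, take $R_n=R^{\otimes k}\otimes L^j$. Since $|R|<d^a$, this proves (2).

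The object $P^*$ is a projective generator. Hence $\dim V_{a+n}\ge\dim\Hom(P^*,L^n)$ is at least the length of $L^n$, which is at least a positive constant times $d^n$. Since $V_n\neq0$ for all $n$, part (3) follows.
\end{proof}

For fusion categories the next statement is the universal grading of Gelaki and Nikshych \cite{GN08}. It is the only place where the characteristic matters.

\begin{prop}\label{prop:grading}
Assume that $\bk$ has characteristic zero or that $\CC$ is semisimple. Then $\CC_L$ is the trivial component of a faithful grading of $\CC$ by a finite abelian group.
\end{prop}

\begin{proof}
Embed $\CC$ in $Z(\CC)$ by its braiding. Let $\CE$ be the centralizer of $\CC_L$ in $Z(\CC)$, and let $X$ be a projective generator of $\CE$. By Theorem \ref{thm:centralizer}, an object $Y\in\CC$ lies in $\CC_L$ if and only if $m_{X,Y}=1$, where the double braiding is taken in $Z(\CC)$. The hexagon axioms give
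\begin{equation}\label{eq:hexagon}
m_{X,Y\otimes Y'}=(c_{Y,X}\otimes1)(1\otimes m_{X,Y'})(c_{Y,X}^{-1}\otimes1)(m_{X,Y}\otimes1).
\end{equation}
In particular $m_{X,Y\otimes L}=m_{X,Y}\otimes1$. By naturality with respect to $\delta_Y$, the morphism $m_{X,Y}$ is then an endomorphism of the comodule $\Xi(X\boxtimes Y)$. By Theorem \ref{thm:comodules} it lies in $A\otimes\End(Y)$, where $A=\End_\CC(X)$. Choose a basis $(e_i)$ of $A$ and write
\[
m_{X,Y}=\sum_i e_i\otimes(z_i)_Y,\qquad z_i\in\End(\id_\CC).
\]
Equation \eqref{eq:hexagon} becomes
\begin{equation}\label{eq:monoid}
\sum_i e_i\otimes(z_i)_{Y\otimes Y'}=\sum_{i,j}e_je_i\otimes(z_i)_Y\otimes(z_j)_{Y'} .
\end{equation}

Let $\CO$ be the subalgebra of the finite-dimensional commutative algebra $\End(\id_\CC)$ generated by the $z_i$. Since $m$ is invertible, $U=\Spec\CO$ is a finite closed subscheme of the algebraic group $A^\times$. Taking $Y=\one$ shows that it contains $1$. The map from $\CO\otimes\CO$ to the natural endomorphisms of the functor $\otimes$ is injective, so \eqref{eq:monoid} shows that $U$ is closed under multiplication. Being a finite closed submonoid of a group scheme, $U$ is a subgroup scheme.

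This group scheme is reduced. In characteristic zero this is Cartier's theorem, and in the semisimple case $\End(\id_\CC)$ itself is reduced. Hence $\CO$ is the algebra of functions on a finite group $U\subseteq A^\times$. Its primitive idempotents decompose $\CC$ into non-zero summands $\CC_u$, with $m_{X,Y}=u\otimes1$ for $Y\in\CC_u$. By \eqref{eq:monoid} we have $\CC_u\otimes\CC_v\subseteq\CC_{vu}$, and $U$ is abelian because $\CC$ is braided. The trivial component is $\CC_L$.
\end{proof}

\subsection{Sliding one handle over many others}

Let $F\in\End(L^2)$. Let $K(F)$ be the largest subobject $K\subseteq L$ such that $F$ vanishes on $K\otimes L$. Let $Q(F)$ be the smallest subobject $Q\subseteq L$ such that $\im F\subseteq Q\otimes L$. For $j\ge1$ put
\[
F_j=b_j^{-1}(1_{j-1}\otimes F)\,b_j\in\End(L^{j+1}),\qquad b_j=c_{L,L^{j-1}}\otimes1 .
\]
Thus $F_j$ applies $F$ to the first and the $(j+1)$-st factor. We let it act on higher powers of $L$ by adding identities on the right. It is conjugate by a braid to $F\otimes1$. Define subobjects of $L^{g+1}$ by
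\[
K_g(F)=\bigcap_{j=1}^g\ker F_j\supseteq K(F)\otimes L^g,\qquad
Q_g(F)=\sum_{j=1}^g\im F_j\subseteq Q(F)\otimes L^g .
\]

\begin{lem}\label{lem:decay}
The quotients $K_g(F)/(K(F)\otimes L^g)$ and $(Q(F)\otimes L^g)/Q_g(F)$ have Frobenius--Perron dimension at most $d^{g+1}(1-d^{-2})^g$.
\end{lem}

\begin{proof}
Drop $F$ from the notation and put $x_g=|K_g|-|K|d^g$, so that $x_0\le d$. Let $Y\subseteq L^{g-1}\otimes L$ be the image of $K_{g-1}$ under $c_{L,L^{g-1}}$, and let $I$ be the image of $Y\otimes L$ under $1_{g-1}\otimes F$. Since $K_g$ is the kernel of $F_g$ on $K_{g-1}\otimes L$, we have $x_g=dx_{g-1}-|I|$.

By adjunction, $K$ is the kernel of
\[
F^\flat=(F\otimes1)(1\otimes\mathrm{coev}_L)\colon L\to L^2\otimes L^* .
\]
The morphism $1_{g-1}\otimes F^\flat$ maps $Y$ into $I\otimes L^*$, and its kernel is $L^{g-1}\otimes K\subseteq Y$. Therefore $x_{g-1}\le d|I|$, and $x_g\le d(1-d^{-2})x_{g-1}$. This proves the first bound. The second is the first one in the opposite category.
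\end{proof}

Put $\check W=c^{-1}Wc$.

\begin{lem}\label{lem:slide}
We have $K(W-z)=0$ for every scalar $z\ne1$, and
\[
K(W-1)=\im\pi,\quad Q(\check W-1)=\ker\pi,\qquad
K(\check W-1)=\im\varpi,\quad Q(W-1)=\ker\varpi .
\]
\end{lem}

\begin{proof}
We use the identities
\[
W(1\otimes\eta)=\Delta,\quad(\eps\otimes1)W=\mu,\quad W(\eta\otimes1)=\eta\otimes1,\quad(1\otimes\eps)W=1\otimes\eps .
\]
Let $f$ be a morphism into $L$ and $q$ a morphism out of $L$.

If $(W-z)(f\otimes1)=0$, then $\Delta f=zf\otimes\eta$. Applying $1\otimes\eps$ and $\eps\otimes1$ gives $f=zf$ and $f=z\pi f$. Together with the third identity, this determines $K(W-z)$ for all $z$.

If $(1\otimes q)(W-1)=0$, then $q\mu=\eps\otimes q$, and so $q=q\pi$. The converse is the fourth identity. This determines $Q(\check W-1)$.

Finally, $(W-1)(1\otimes f)=0$ is equivalent to $\mu(1\otimes f)=\eps\otimes f$, and $(q\otimes1)(W-1)=0$ is equivalent to $(q\otimes1)\Delta=q\otimes\eta$. The last two equalities follow from Theorem \ref{thm:integrals}.
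\end{proof}

\section{The reconstruction theorem}\label{sec:main}

In this section primes denote the data attached to a second category $\CC'$.

\begin{thm}\label{thm:main}
Let $\CC,\CC'$ be finite ribbon categories. Assume that $\bk$ has characteristic zero or that both categories are semisimple. The following are equivalent.
\begin{enumerate}[(1)]
\item $\CC'$ is ribbon equivalent to a sign twist of $\CC$.
\item The representations $V_n$ and $V_n'$ of $\CH_n$ are isomorphic for all $n$.
\item The representations $V_n$ and $V_n'$ of $\CH_n$ are projectively equivalent for infinitely many $n$.
\end{enumerate}
If both categories are modular, these are also equivalent to each of the following.
\begin{enumerate}[(1),start=4]
\item The projective representations of the mapping class group of $\Sigma_n$ on $V_n$ and $V_n'$ are equivalent for all $n$.
\item They are equivalent for infinitely many $n$.
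\end{enumerate}
\end{thm}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ and $(1)\Rightarrow(4)\Rightarrow(5)\Rightarrow(3)$ follow from Section \ref{sec:definition}. The implication $(3)\Rightarrow(1)$ takes three steps.

Fix projective equivalences $\Phi_N\colon V_N\to V_N'$ for $N$ in an infinite set. All limits are taken along this set. By Lemma \ref{lem:growth}(3) we have $d=d'$. If $f$ is a structure morphism of $\CC$, given by a fixed expression, then $f'$ denotes the value of the same expression in $\CC'$.

\medskip
\noindent\textbf{Step 1}: Compare the kernels of structure morphisms.
\smallskip

Let $\CR_h$ be the set of pairs $(f,f')\in\End(L^h)\times\End(L'^h)$ such that
\[
\rank\bigl(\Phi_N(f\otimes1_{N-h})_*-(f'\otimes1_{N-h})_*\Phi_N\bigr)=o(d^N).
\]
It is a subalgebra. It is stable under conjugation by braids, because $\Phi_N$ intertwines braids up to scalars. Tensoring with an identity on the right maps $\CR_h$ into $\CR_{h+1}$, and hence so does tensoring on the left. For a structure morphism $f$, we write $f\in\CR_h$ to mean $(f,f')\in\CR_h$.

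\begin{lem}\label{lem:approximate}
We have $W^{\pm1},c^{\pm1}\in\CR_2$ and $T^{\pm1},\pi,\varpi\in\CR_1$.
\end{lem}

\begin{proof}
Put $g=\lfloor N/2\rfloor$ and $n=N-g-1$. All operators below act on $V_N$ or $V'_N$.

Write $\Phi_NW_*=zW'_*\Phi_N$, where the scalar $z$ depends on $N$. The same relation, with the same $z$, holds for the conjugates $W_j$ and $\check W_j$. The common fixed space of $W_1,\dots,W_g$ contains $\eta\otimes V_{N-1}$, and $\Phi_N$ maps it onto $V\bigl(K_g(W'-z^{-1})\otimes L'^n\bigr)$. If $z\ne1$, Lemmas \ref{lem:growth}, \ref{lem:decay} and \ref{lem:slide} give
\[
\gamma d^{N-1}\le d^N(1-d^{-2})^g ,
\]
which fails for large $N$. So $z=1$ for large $N$, and $W^{\pm1}\in\CR_2$.

Let $(e,F,G)$ be either $(\pi,W-1,\check W-1)$ or $(\varpi,\check W-1,W-1)$. Then $\im e=K(F)$ and $\ker e=Q(G)$. Consider the subspaces
\[
A_N=\bigcap_{j=1}^g\ker(F_j)_*,\qquad B_N=\sum_{j=1}^g\im(G_j)_*
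\]
of $V_N$. For large $N$ we have $\Phi_N(A_N)=A'_N$ and $\Phi_N(B_N)=B'_N$. We compare them with the image and the kernel of $e_*$.
\begin{itemize}
\item By left exactness, $A_N=V(K_g(F)\otimes L^n)$. It contains $\im e_*$, with codimension at most $d^N(1-d^{-2})^g$ by Lemma \ref{lem:decay}.
\item The space $B_N$ lies in $\ker e_*=V(Q(G)\otimes L^g\otimes L^n)$. It contains $V(Q_g(G)\otimes P_n)$, because the epimorphism $(L^{g+1})^{\oplus g}\to Q_g(G)$ splits after tensoring with $P_n$. So its codimension in $\ker e_*$ is at most $d^N(1-d^{-2})^g+d^{g+1}|R_n|$.
\end{itemize}
Both bounds are $o(d^N)$, and the same holds in $\CC'$. Hence the subspace
\[
\bigl(\im e_*\cap\Phi_N^{-1}(\im e'_*)\bigr)\oplus B_N
\]
has codimension $o(d^N)$ in $V_N$. The operator $\Phi_Ne_*-e'_*\Phi_N$ vanishes on it, so $e\in\CR_1$.

Finally, let $f$ be $c$ or $T\otimes1$, and write $\Phi_Nf_*=zf'_*\Phi_N$. The idempotent $\Pi=\pi\otimes\pi$ lies in $\CR_2$, and we have $f\Pi=\Pi$ and $f'\Pi'=\Pi'$. It follows that $(1-z)\Phi_N\Pi_*$ has rank $o(d^N)$. Since $\Pi_*$ has rank $\dim V_{N-2}\ge\gamma d^{N-2}$, we get $z=1$ for large $N$.
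\end{proof}

\begin{prop}\label{prop:kernels}
Let $f\colon\bigoplus_iL^{a_i}\to\bigoplus_jL^{b_j}$ be a matrix of structure morphisms. If $\ker f\simeq\one^{\oplus r}$ and $\ker f'\simeq\one^{\oplus r'}$, then $r=r'$.
\end{prop}

\begin{proof}
For $x\colon L^a\to L^b$ and $h\ge a,b$, put
\[
\tilde x=(1_b\otimes\eta^{\otimes(h-b)})\,x\,(1_a\otimes\eps^{\otimes(h-a)})\in\End(L^h).
\]
This operation is linear and preserves composition. For $h=2$ the generators give $c^{\pm1}$ and
\begin{gather*}
\tilde\eta=\tilde\eps=\pi\otimes\pi,\qquad
\tilde\varpi=\varpi\otimes\pi,\qquad
\tilde\vartheta^\pm=\pi T^{\pm1}\otimes\pi,\\
\tilde\Delta=W(1\otimes\pi),\qquad
\tilde\mu=c(\pi\otimes1)W,\qquad
\tilde S=c(\pi\otimes1)W^{-1}(1\otimes\pi).
\end{gather*}
These lie in $\CR_2$ by Lemma \ref{lem:approximate}. If $y=1_i\otimes x\otimes1_j$ for a generator $x$, and $h\ge i+j+2$, then $\tilde y$ is obtained from $1_i\otimes\tilde x\otimes1_j\otimes\pi^{\otimes(h-i-j-2)}$ by composing with braids on both sides. Hence, for every structure morphism $y$, we have $\tilde y\in\CR_h$ for all large $h$.

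Fix such an $h$ for all entries of $f$. Let $F$ be the matrix obtained by stacking $\tilde f$ on the diagonal matrix with entries $1_h-\tilde1_{a_i}$. Its entries lie in $\CR_h$, and $\ker F\simeq\ker f$. The kernel of $(F\otimes1_{N-h})_*$ is therefore isomorphic to $V(\ker f\otimes L^{N-h})$, and we obtain
\[
r\dim V_{N-h}=r'\dim V'_{N-h}+o(d^N).
\]
The case of the zero morphism $\one\to\one$ gives $\dim V_{N-h}=\dim V'_{N-h}+o(d^N)$. Since $\dim V_{N-h}\ge\gamma d^{N-h}$, we conclude that $r=r'$.
\end{proof}

\medskip
\noindent\textbf{Step 2}: Construct an equivalence $\Psi\colon\CC_L\to\CC'_{L'}$.
\smallskip

We first replace the maps $\Phi_N$ by a compatible family.

\begin{prop}\label{prop:phi}
There are linear isomorphisms $\phi\colon V_n\to V'_n$, for all $n\ge0$, such that $\phi(1_\one)=1_\one$, $\phi(v\otimes w)=\phi(v)\otimes\phi(w)$, and
\[
\phi\,(1_i\otimes x\otimes1_j)_*=(1_i\otimes x'\otimes1_j)_*\,\phi
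\]
for every generator $x$ and all $i,j$.
\end{prop}

\begin{proof}
Fix $n$. Put $X=\bigoplus_{i\le n}L^i$ and $E=V(X)=\bigoplus_{i\le n}V_i$. Equip $E$ with the following finite family of operations $t$:
\begin{itemize}
\item the projections onto the $V_i$, and the inclusion $\bk=V_0\to E$;
\item the product $E\otimes E\to E$, taken to be zero on $V_i\otimes V_j$ when $i+j>n$;
\item the maps $(1_i\otimes x\otimes1_j)_*$ whose source and target have degree at most $n$, extended by zero on the other summands.
\end{itemize}
Equip $E'$ in the same way.

Fix $r$. The spaces $E^{\otimes s}$ for $s\le r$, with the adjacent transpositions and the maps $t\otimes1$, form a representation $M$ of a finite quiver. Likewise we get $M'$. By Corollary \ref{cor:trivial}, the subobject $E^{\otimes s}\otimes\one\subseteq X^{\otimes s}$ is the common kernel of the $s$ morphisms that apply $\delta_X-1\otimes\eta$ to one factor. These are matrices of structure morphisms. Every arrow of $M$ is also the restriction of a matrix of structure morphisms; for the transpositions we use $c_{X,X}$.

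Let $R$ be any finite-dimensional representation of the quiver. Adding the linear equations that define a homomorphism, we see that the trivial object
\[
\Hom(R,M)\otimes\one\subseteq\bigoplus_{s\le r}R_s^*\otimes X^{\otimes s}
\]
is the kernel of a matrix $f$ of structure morphisms. The kernel of $f'$ is $\Hom(R,M')\otimes\one$. By Proposition \ref{prop:kernels} and Theorem \ref{thm:Auslander}, we have $M\simeq M'$. Since $r$ was arbitrary, Lemma \ref{lem:Tannaka} shows that the set $I_n$ of isomorphisms $E\to E'$ preserving all operations is not empty.

The set $I_n$ is a torsor under the algebraic group of automorphisms of $E$ preserving the operations. For $k\ge n$, the image of the restriction map $I_k\to I_n$ is an orbit of a closed subgroup, so it is closed. These images decrease with $k$, and hence they stabilize. The stable images form an inverse system of non-empty sets with surjective transition maps. Any element of its limit is the required family.
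\end{proof}

\begin{prop}\label{prop:Psi}
There is a braided tensor equivalence $\Psi\colon\CC_L\to\CC'_{L'}$ which sends $L$ to $L'$, each generator $x$ to $x'$, and $\delta_X$ to $\delta'_{\Psi(X)}$ for every $X\in\CC_L$.
\end{prop}

\begin{proof}
Let $\CG$ be the set of all pairs of morphisms $f\colon L^a\to L^b$ and $f'\colon L'^a\to L'^b$ such that
\[
\phi(1_i\otimes f\otimes1_j)_*=(1_i\otimes f'\otimes1_j)_*\phi\qquad\text{for all } i,j.
\]
It is closed under compositions, tensor products and linear combinations, and it contains the pairs of generators. It contains $(v,\phi(v))$ for $v\in V_b$, because $(1_i\otimes v\otimes1_j)w$ is obtained from $v\otimes w$ by a braid. We claim that $\CG$ is the graph of a bijection.

Choose $k\ge1$ with $\alpha^{\otimes k}\simeq\one$ and $\alpha'^{\otimes k}\simeq\one$. Factor $\varpi^{\otimes k}=\xi\zeta$, with $\xi\colon\one\to L^k$ and $\zeta\colon L^k\to\one$. The vector $\xi'=\phi(\xi)$ is non-zero and fixed by $\varpi'^{\otimes k}$, so $\varpi'^{\otimes k}=\xi'\zeta'$ for a unique $\zeta'$. Both $(\xi,\xi')$ and $(\xi\zeta,\xi'\zeta')$ lie in $\CG$, and $\xi'$ is a monomorphism. Hence $(\zeta,\zeta')\in\CG$. So $\CG$ contains the pair formed by
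\[
\beta=\zeta(1_{k-1}\otimes\mu)\colon L^k\otimes L\to\one
\]
and its analogue $\beta'$.

By Theorem \ref{thm:integrals}(3), $\beta$ restricts to a duality pairing between $\alpha^{\otimes(k-1)}\otimes L$ and $L$. Thus there is $\kappa\colon\one\to L\otimes L^k$ with $(1\otimes\beta)(\kappa\otimes1)=1_L$. For $f\colon L^a\to L^b$ with $a\ge1$, this gives
\[
f=(1_b\otimes\beta)(f^\sharp\otimes1),\qquad
f^\sharp=(f\otimes1_k)(1_{a-1}\otimes\kappa)\colon L^{a-1}\to L^{b+k}.
\]
By induction on $a$, every $f$ is built from $\beta$ and a single vector, and this vector has the form $(f\otimes1)_*(v)$. Hence every $f$ occurs in a pair in $\CG$, and $(f,0)\in\CG$ forces $f=0$. The same argument applies in $\CC'$, and the claim follows.

Let $\CL\subseteq\CC_L$ consist of the direct summands of finite sums of powers of $L$. The bijection defines a linear braided monoidal equivalence $\Psi\colon\CL\to\CL'$ preserving the generators. By Lemma \ref{lem:growth}(1), $\CL$ contains all projective objects of $\CC_L$. They can be recognized inside $\CL$: an object $P$ is projective if and only if, for every non-zero $X\in\CL$, it is a summand of $Y\otimes X$ for some $Y\in\CL$. For one direction take $Y=P\otimes X^*$, and for the other take $X$ projective.

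So $\Psi$ restricts to an equivalence between the categories of projective objects. This extends to an equivalence $\CC_L\to\CC'_{L'}$, characterized by $\Hom(\Psi(P),\Psi(X))=\Hom(P,X)$ for projective $P$. In particular the extension agrees with $\Psi$ on $\CL$. The tensor product is exact and every object has a projective presentation, so the braided tensor structure of $\Psi$ extends uniquely. Finally, $\Psi$ preserves $\delta_{L^n}$, which is a structure morphism. By naturality it preserves every $\delta_X$.
\end{proof}

\medskip
\noindent\textbf{Step 3}: Extend $\Psi$ to a sign twist of $\CC$.
\smallskip

By Proposition \ref{prop:grading} there are faithful gradings $\CC=\bigoplus_{u\in U}\CC_u$ and $\CC'=\bigoplus_{u\in U'}\CC'_u$, with $\CC_0=\CC_L$ and $\CC'_0=\CC'_{L'}$. We identify $\CC_0$ with $\CC_0'$ by $\Psi$. Under $\Xi$, the $L$-comodules in $\CC_0$ correspond to the category
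\[
\CM=\bigoplus_{u\in U}\CM_u,\qquad\CM_u=\overline\CC_{-u}\boxtimes\CC_u .
\]
The morphisms \eqref{eq:comodule_braiding} are expressed through data preserved by $\Psi$. So $\Psi$ induces a braided tensor equivalence $\Theta\colon\CM\to\CM'$ which preserves $1\boxtimes\theta$ and is the identity tensor functor on $\CM_0$. By (G1), the $\CM_u$ are the indecomposable summands of the $\CM_0$-module category $\CM$. Hence $\Theta$ matches the homogeneous components. We use it to identify the groups $U$ and $U'$.

We now separate the two tensor factors of $\Theta$.

\begin{lem}\label{lem:factor}
There are equivalences $G_u\colon\overline\CC_{-u}\to\overline{\CC'}_{-u}$ and $F_u\colon\CC_u\to\CC'_u$ with $\Theta|_{\CM_u}\simeq G_u\boxtimes F_u$. Moreover, the tensor structure of $\Theta$ on $\CM_u\times\CM_v$ is the exterior product of two natural isomorphisms
\[
G_u(-)\otimes G_v(-)\to G_{u+v}(-\otimes-),\qquad
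J_{u,v}\colon F_u(-)\otimes F_v(-)\to F_{u+v}(-\otimes-).
\]
\end{lem}

\begin{proof}
Take a simple object $X\boxtimes Y\in\CM_u$. Its image is a simple object $X'\boxtimes Y'$. By (G1), the $\CM_0$-module functor $\Theta|_{\CM_u}$ is induced by an isomorphism of algebras
\[
(X\otimes X^*)\boxtimes(Y\otimes Y^*)\to(X'\otimes X'^*)\boxtimes(Y'\otimes Y'^*)
\]
in $\CM_0$. Since $V(Y\otimes Y^*)=\bk$, the subalgebra $(X\otimes X^*)\boxtimes\one$ is the largest subobject of the source that lies in $\overline\CC_0\boxtimes\one$. The other factor, and the factors of the target, are characterized in the same way. So the isomorphism preserves both factors and is the exterior product of its restrictions. This gives $\Theta|_{\CM_u}\simeq G_u\boxtimes F_u$ as left module functors.

The braiding identifies the right action of the trivial component with the left action, and in this way $G_u$ and $F_u$ become bimodule functors. Since $\Theta$ is braided, the isomorphism above is one of bimodule functors. By (G2) there is a module equivalence $F_{u,v}\colon\CC_{u+v}\to\CC'_{u+v}$ with
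\[
F_{u,v}(-\otimes-)\simeq F_u(-)\otimes F_v(-),
\]
and similarly there is $G_{u,v}$. The tensor structure of $\Theta$ is balanced over $\CM_0$. It therefore descends to an isomorphism of module functors
\[
G_{u,v}\boxtimes F_{u,v}\to G_{u+v}\boxtimes F_{u+v}.
\]
The space of module transformations between these functors is the tensor product of the corresponding spaces for the two factors. Each of the latter has dimension at most one: by (G1) a module transformation is determined by its value on one simple object, and equivalences preserve simple objects. Hence the isomorphism is an exterior product.
\end{proof}

Put $F=\bigoplus_uF_u\colon\CC\to\CC'$ and $J=(J_{u,v})$. The associativity diagram for $(F,J)$ commutes up to a natural automorphism, and so does the one for the functors $G_u$. The exterior product of these two automorphisms is the identity, since $\Theta$ is a tensor functor. So the automorphism for $(F,J)$ is a scalar $a(u,v,w)$ that depends only on the degrees. For the same reason, $(F,J)$ preserves the braiding up to scalars $b(u,v)$.

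Thus $(F,J)$ is a braided tensor equivalence once the associator and the braiding of $\CC$ are rescaled by $a$ and $b$. The pentagon and hexagon axioms in $\CC$ and $\CC'$ say that $(a,b)$ is an abelian 3-cocycle on $U$ with values in $\bk^\times$.

Since $\Theta$ preserves $1\boxtimes\theta$, we have $F(\theta_X)=\theta'_{F(X)}$. The identity $m_{X,Y}=\theta_{X\otimes Y}(\theta_X^{-1}\otimes\theta_Y^{-1})$ holds in both categories, so $b(u,v)b(v,u)=1$. Hence the quadratic form $u\mapsto b(u,u)$ is a homomorphism with values in $\{\pm1\}$. It equals $(-1)^{\chi(u)}$ for a homomorphism $\chi\colon U\to\Zb_2$.

An abelian 3-cocycle is determined up to a coboundary by its quadratic form \cite{EM54}, \cite[Section 8.4]{EGNO15}. After rescaling the $J_{u,v}$ we may therefore assume that $a=1$ and $b(u,v)=(-1)^{\chi(u)\chi(v)}$. Then $(F,J)$ is a ribbon equivalence from the sign twist of $\CC$ defined by $\chi$ to $\CC'$. This proves Theorem \ref{thm:main}. \qed

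\begin{cor}
Let $\CC,\CC'$ satisfy the hypotheses and condition (3) of Theorem \ref{thm:main}. They are ribbon equivalent in each of the following cases.
\begin{enumerate}[(1)]
\item $\CC$ has no non-trivial $\Zb_2$-grading.
\item $\CC$ and $\CC'$ are complex fusion categories whose simple objects have positive dimensions.
\end{enumerate}
\end{cor}

\begin{proof}
The first case is immediate. For the second, a sign twist changes the sign of the dimension of every odd object.
\end{proof}

\begin{expl}
Let $\CC$ be the category of modules over the small quantum group $u_q(\mathfrak{sl}_2)$ at a complex root of unity of odd order. A $\Zb_2$-grading is given by a central grouplike element of order at most two, and all grouplike elements have odd order. Hence any modular category that is not ribbon equivalent to $\CC$ has a different mapping class group representation in every sufficiently large genus.
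\end{expl}

\begin{rem}
Steps 1 and 2 hold for all finite ribbon categories in every characteristic. Step 3 does need a hypothesis. In characteristic $2$, let $H=\bk[x]/(x^2)$ with $x$ primitive. The $R$-matrices $1\otimes1$ and $1\otimes1+x\otimes x$, with the identity twist, give two symmetric ribbon structures on the category of $H$-modules. They are inequivalent, because the second has no symmetric fiber functor to vector spaces \cite{Ven16}, and sign twists are trivial in this characteristic. The coend is a trivial object, so $c_{L,Y}$ is the same for both structures. By \eqref{eq:coend} they have the same handlebody group representations. We do not determine the ambiguity for non-semisimple categories in positive characteristic.
\end{rem}

\end{document}
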